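# The Cohen–Jones–Segal conjecture for cubic surfaces and Fano hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Cohen–Jones–Segal conjecture predicts that based holomorphic spheres of large degree in a Fano manifold $X$ approximate the homotopy type of $\Omega^2X$. Under a dimension bound on curves of low degree, we prove that the only obstruction is disconnectedness. The conjecture follows for all smooth cubic surfaces, for all smooth cubics of dimension at least four, and for general Fano hypersurfaces of index at least three. We also prove its stable form for every rationally connected projective manifold.

## 1. Introduction

Let $X$ be a complex projective manifold with base point $x$, and let $\alpha\in H_2(X,\mathbb Z)$. Consider the inclusion
$$i_\alpha:\mathrm{Hol}^*_\alpha(S^2,X)\longrightarrow\Omega^2_\alpha X .$$
Segal [Se] proved that for $X=\mathbb P^n$ its connectivity tends to infinity with $\alpha$. The prediction that Fano manifolds behave in the same way is known as the Cohen–Jones–Segal conjecture; see [CJS] and the survey [Sv].

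**Previous results.** Segal's theorem was extended to:

- flag manifolds [BHMM];
- toric varieties, by Guest [Gu], Mostovoy–Munguia-Villanueva [MV] and Kozlowski–Yamaguchi [KY];
- certain compactifications of solvable groups [BHM];
- in homological form, certain blow-ups of projective space, including the quintic del Pezzo surface [DT], and quartic del Pezzo surfaces [DLTT].

Browning and Sawin [BS] obtained related cohomological results for affine hypersurfaces whose dimension is exponentially large in the degree. To my knowledge, the conjecture was open for cubic surfaces and for all projective hypersurfaces of degree at least three covered below.

The conjecture can fail on $\pi_0$. Multiple covers of free curves of anticanonical degree two fill out components of their own. This produces extra components for hypersurfaces of degree $N-1$ or $N$ in $\mathbb P^N$ with $N\geq4$, and for del Pezzo surfaces of degree two.

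**Results.** Put $\deg\alpha=-K_X\cdot\alpha$. Let $\mathsf C\subset H_2(X,\mathbb R)$ be a cone with nonempty interior, spanned by finitely many classes of free rational curves. The *depth* of a class is its distance from the complement of $\mathsf C$. "For deep $\alpha$" means "for all integral $\alpha$ of sufficiently large depth". We use the following condition.

> **(D)** For each $z\in X$ and $\delta\ge1$, the genus zero stable maps of degree at most $\delta$ through $z$ sweep out a set of dimension at most $\delta$.

It concerns only $\delta<\dim X$. It holds for del Pezzo surfaces, and whenever the stable maps through each point have the expected dimension.

**Theorem 1.** *Let $X$ be a Fano manifold satisfying (D), and let $x$ be very general. The following are equivalent.*

*(a) For deep $\alpha$, the space of free maps $\mathbb P^1\to X$ of class $\alpha$ is irreducible or empty.*

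*(b) For every $k$, the map $i_\alpha$ is $k$-connected for deep $\alpha$.*

**Corollary 2.** *For a very general base point, the connectivity of $i_\alpha$ tends to infinity in each of the following cases.*

1. *$X$ is a del Pezzo surface of degree at least $3$, and the nef class $\alpha$ moves away from the boundary of the nef cone.*
2. *$X$ is a del Pezzo surface of degree $1$ or $2$, and $\alpha$ also moves away from the line $\mathbb RK_X$.*
3. *$X\subset\mathbb P^N$, $N\ge4$, is a general hypersurface of degree at most $N-2$, and $\deg\alpha\to\infty$.*
4. *$X$ is any smooth cubic of dimension at least $4$, and $\deg\alpha\to\infty$.*

Here "moves away" means that the distance tends to infinity. The degree bounds in (1) and (3) are sharp, by the examples above.

The proof uses the following extension of the stable theorem for projective toric manifolds ([Gu], [KY, Theorem 4.2]). The notation is explained in §2.

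**Theorem 3.** *Let $X$ be any rationally connected projective manifold. For every marking $\mathbf y$, gluing the curve of Lemma 2.1 at any marked point gives a weak equivalence*
$$\operatorname{hocolim}_N M_{\alpha+N\gamma_0}(\mathbf y)\simeq\Omega_\alpha(\mathbf y).$$
*In particular, $\operatorname{hocolim}_N\mathrm{Hol}^*_{\alpha+N\gamma_0}(S^2,X)\simeq\Omega^2_0X$ for very general $x$.*

Unlike the earlier results, Theorem 1 gives no explicit range. I do not know whether (D), which is used only in Proposition 5.2, can be removed.

**Method.** Theorem 3 uses the many-bubble gluing of Taubes [Ta], Donaldson [Do] and Gournay [Go]. That method was recently applied to rationally connected manifolds, to prove the Oka property, the integral Hodge conjecture for one-cycles, and results on Lawson homology [P1–P3]. I claim no novelty for the method.

The main new step is stability in a fixed degree. We degenerate the source to $m$ concurrent lines, each carrying about $1/m$ of the class. Outside a set of large codimension, each line can split off a fixed curve. A Künneth argument then shows that homology in degrees below $m$ comes from smaller classes. We conclude by finite generation, in the spirit of [EVW].

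## 2. Gluing

In §§2–3, $X$ is a rationally connected projective manifold of dimension $n$. We use standard facts on rational curves from [Ko]. In particular, $X$ is simply connected, and Fano manifolds are rationally connected.

Fix a countable algebraically closed field of definition $\Bbbk\subset\mathbb C$. A point is *very general* if it lies on no proper subvariety defined over $\Bbbk$. All rational curves through such a point are free.

A *marking* is a map $\mathbf y:P\to X$, where $P\subset\mathbb P^1$ is finite and nonempty. Let $\Omega_\alpha(\mathbf y)$ be the space of continuous maps of class $\alpha$ extending $\mathbf y$. It is homotopy equivalent to $\Omega^2_0X\times(\Omega X)^{|P|-1}$.

Let $M_\alpha(\mathbf y)$ be the subspace of holomorphic maps $f$ with $H^1(f^*T_X(-P))=0$. It is smooth of dimension $\deg\alpha-n(|P|-1)$. We write $M_\alpha(y)$ for the marking $\infty\mapsto y$. Thus $M_\alpha(x)=\mathrm{Hol}^*_\alpha(S^2,X)$ for very general $x$.

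Choose a point of $P$, and a coordinate in which it is $\infty$. A free map $\phi$ with $\phi(\infty)=\mathbf y(\infty)$ extends to a family $\phi_y$ with $\phi_y(\infty)=y$, for $y$ nearby. For $f$ in a compact set and $q$ near $\infty$, attach $\phi_{f(q)}$ to $f$ at $q$. Then smooth the node with a small positive parameter. This defines a homotopy class
$$\sigma_\phi:M_\alpha(\mathbf y)\to M_{\alpha+[\phi]}(\mathbf y).$$

Unobstructed stable maps form a smooth stack with normal crossings boundary [FP]. So smoothings with prescribed gluing angles are unique up to homotopy. Moving the attaching points gives the following usual properties, all up to homotopy.

- The operator $\sigma_\phi$ depends only on the component of $\phi$.
- The operators commute, and a composite is obtained by attaching all the curves at once.
- At one marked point, $\sigma_\phi\sigma_\psi=\sigma_{\phi\psi}$, where $\phi\psi:=\sigma_\phi(\psi)$.
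- The operator $\sigma_\phi$ is compatible with the equivalence $\Omega_\alpha(\mathbf y)\simeq\Omega_{\alpha+[\phi]}(\mathbf y)$ given by topological gluing.

Thus $\Pi_y=\coprod_\alpha\pi_0M_\alpha(y)$ is a commutative monoid. For very general $x$, the Galois group of $\Bbbk(x)$ acts on the monoid $\Pi_x$. Its orbits correspond to the irreducible components of the space of unbased free maps.

**Lemma 2.1.** *There is a complex manifold $\mathcal B$ of maps $\phi$, of one class $\gamma_0$, with $d\phi(\infty)=0$ and $H^1(\phi^*T_X(-2))=0$, such that evaluation at $\infty$ is a surjective submersion $\mathcal B\to X$ with connected fibres. The resulting element $\phi_0\in\Pi_x$ is Galois invariant.*

*Proof.* We use Kollár's device of gluing all conjugates. Fix an ample class, and a degree bound such that very free curves within that bound cover $X$. The product of all elements of $\Pi_x$ within the bound is Galois invariant. It therefore defines a component $\mathcal N$ of the space of very free maps whose general evaluation fibre is connected.

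Evaluation on $\mathcal N$ is surjective. Indeed, any $y$ is joined to a very general point by one of the factors. Attach the other factors there and smooth, keeping $y$.

Let $c,c',c''\in\mathcal N_y$, and deform $c$ so that it meets the locus of connected fibres. The pullback of $\mathcal N$ along $c$ is smooth over $\mathbb P^1$ with connected general fibre, so it is connected. Sliding the attached curve along $c$ gives $cc'=cc''$ in $\Pi_y$. By commutativity, all products of two members of $\mathcal N_y$ are equal.

This selects one component over each $y$. Local sections of $\mathcal N$ show that the union of these components is open. Take its very free members and precompose them with $w\mapsto w^2$. ∎

## 3. The stable theorem

*Proof of Theorem 3.* Put the chosen marked point at $\infty$. Let $u_s$, $s\in D^k$, be a family in $\Omega_\alpha(\mathbf y)$ with boundary in $M_\alpha(\mathbf y)$. We show that, after enough gluings, this map of pairs deforms into the holomorphic subspace.

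We may assume that the $u_s$ are smooth, vary continuously in $C^\infty$, and are holomorphic near $\infty$. If $k=0$, we first glue until $\deg\alpha$ is large. There is then a holomorphic bundle $E$ with $H^1(E(-P))=0$ and a continuous family of smooth isomorphisms $E\cong u_s^*T_X$. Trivialize $E$ holomorphically over $\mathbb C$.

**Step 1: the equation.** Choose holomorphic charts $\exp_y:\{\xi\in T_yX:|\xi|<r_0\}\to X$, depending smoothly on $y$, with $\exp_y0=y$ and derivative the identity. Their inverses can be patched with a partition of unity in $y$. The map $\exp_{u_s}\xi$ is holomorphic exactly when
$$\bar\partial\xi+A(\xi)=0.$$
Here $A$ is a pointwise holomorphic function of $\xi$, involving no derivatives of $\xi$, and $A(0)=\bar\partial u_s$.

Let $\mathcal V$ be the Banach space of continuous sections of $E$ vanishing on $P$. The operator $\bar\partial$ has a compact right inverse $G:L^4\to\mathcal V$.

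Choose smooth forms $e_j$, compactly supported in $\mathbb C$, which for every $s$ span the cokernel of $\bar\partial+A'(0)$ on sections vanishing on $P$. This cokernel is zero on $\partial D^k$. Let $\chi(s)$ vanish exactly on $\partial D^k$, and put
$$\omega=\bar\partial u_s+\chi(s)\sum_j\lambda_je_j,\qquad \mathcal F(\zeta,\lambda)=\zeta+G\big(A(\zeta)-\omega\big)\in\mathcal V/H^0(E(-P)).$$
Then $\mathcal F(0,0)=0$. The derivative there is surjective, with finite-dimensional kernel. Fix complements to these kernels, continuously in $s$.

By the Cauchy estimates and the contraction principle, a holomorphic map that is uniformly close to $\mathcal F$ on a fixed ball has a unique small zero in the complement. This zero is regular and depends continuously on parameters.

**Step 2: one bubble.** Let $\phi$ range over a compact subset of $\mathcal B$, and put $y=\phi(\infty)$. Rescale so that $|\exp_y^{-1}\phi(w)|<r_0/2$ for $|w|\geq1$.

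Consider the Banach manifold of maps $\{|w|\le2\}\to X$ near $\phi$ that are continuous, and holomorphic in the interior. Expand such a map on $1\le|w|\le2$ in the chart $\exp_y$. Record the nonnegative part $\eta$ of the Laurent series and the coefficient $v$ of $w^{-1}$.

At $\phi$ we have $(\eta,v)=0$. The derivative of $(\eta,v)$ has kernel $H^0(\phi^*T_X(-2))$ and cokernel $H^1(\phi^*T_X(-2))=0$. So for small $(\eta,v)$ there is a holomorphic function on $|w|>1$,
$$\Theta(\phi,\eta,v)(w)=v/w+O(w^{-2}),\qquad|\Theta|<3r_0/4,$$
such that $\exp_y(\eta+\Theta)$ extends holomorphically over the disc. We can take $\Theta$ holomorphic in $(\eta,v)$, continuous in $\phi$, and equal to $\exp_y^{-1}\phi$ at $(\eta,v)=0$.

**Step 3: placing the bubbles.** Fix a section of $\mathcal B$ near $\mathbf y(\infty)$. Take a square $Q=[-R,R]^2$ containing the support of $\omega$, and so large that every $u_s$ maps the complement of its interior into the domain of this section.

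Paths lift along a surjective submersion with connected fibres, and a lift extends to nearby paths. So $D^k\times[-R,R]$ has a finite open cover $\{O_b\}$ with continuous lifts $\phi_b(s,z)\in\mathcal B$ of $u_s(z)$. These are defined when $(s,\operatorname{Im}z)\in O_b$ and $\operatorname{Re}z\le R$. They agree with the fixed section when $\operatorname{Re}z\le-R$. Choose a subordinate partition of unity $\chi_b$, and cutoffs $\tilde\chi_b$ supported in $O_b$ and equal to $1$ on $\operatorname{supp}\chi_b$.

For each $b$, take the points in $Q$ of a square lattice of mesh $h$. Offset the lattices so that all rows are at distance at least $5ch$ from one another and from $P$, where $0<c<1/5$ is independent of $h$. For a point $z_\nu^0$ of the $b$-th lattice and $t\in[0,1]$, put
$$z_\nu=z^0_\nu-3R\big(1-t\,\tilde\chi_b(s,\operatorname{Im}z^0_\nu)\big),\qquad v_\nu=\frac{\chi_b(s,\operatorname{Im}z_\nu^0)\,\omega(z_\nu^0)}{\pi L}.$$

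Let $\phi_\nu$ be $\phi_b(s,z_\nu)$, or the value of the fixed section if $\tilde\chi_b=0$. These bubbles lie in a compact set independent of $h$. Choose the constant $L$ so large that Step 2 applies to the $v_\nu$, and put $\varepsilon=Lh^2$.

**Step 4: solving.** Suppose that $t=1$ or $s\in\partial D^k$. In the first case $v_\nu\ne0$ implies $z_\nu=z_\nu^0$. In the second, $\omega$ and all $v_\nu$ vanish.

Make the charts $\exp_{u_s(z)}$ independent of $z$ on each disc $|z-z_\nu|\le4\varepsilon$. To do so, precompose with a collapsing map that has uniformly bounded derivative and is the identity outside the $5\varepsilon$-discs. The new coefficient $A_h$ is uniformly bounded. It vanishes on the $4\varepsilon$-discs and equals $A$ outside the $5\varepsilon$-discs.

Let $\beta_\nu$ be a standard cutoff, equal to $1$ for $|z-z_\nu|\le ch$ and to $0$ for $|z-z_\nu|\geq2ch$. Let $\eta_\nu$ be the Cauchy integral of $\zeta(z_\nu+\varepsilon w)$ over $|w|=3$. Put
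$$\Theta_\nu(z)=\Theta(\phi_\nu,\eta_\nu,v_\nu)\Big(\frac{z-z_\nu}{\varepsilon}\Big),\qquad\xi=\zeta+\sum_\nu\beta_\nu\Theta_\nu,$$
$$\mathcal F_h(\zeta,\lambda)=\zeta+G\Big(A_h(\xi)+\sum_\nu\Theta_\nu\bar\partial\beta_\nu\Big).$$
At a zero of $\mathcal F_h$, the section $\zeta$ is holomorphic on the $4\varepsilon$-discs. Also $\exp\xi$ is holomorphic outside the $\varepsilon$-discs. By Step 2 it extends to a holomorphic map $f:\mathbb P^1\to X$ with marking $\mathbf y$.

We claim that $\mathcal F_h\to\mathcal F$ uniformly on a fixed small ball as $h\to0$. There are $O(h^{-2})$ bubbles, and $|\Theta_\nu|\le C\varepsilon/|z-z_\nu|$. So, outside the $\varepsilon$-discs,
$$\Big\|\sum\beta_\nu\Theta_\nu\Big\|_{L^4}^4=O(h^{-2}\varepsilon^2)\to0 .$$
The total area of the $5\varepsilon$-discs also tends to zero. Hence $A_h(\xi)\to A(\zeta)$ in $L^4$.

Next,
$$\Theta_\nu\bar\partial\beta_\nu=\frac{\varepsilon v_\nu\,\bar\partial\beta_\nu}{z-z_\nu}+O(\varepsilon^2h^{-3}).$$
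The error is $O(h)$. The main term is uniformly bounded and has integral $-\pi\varepsilon v_\nu=-h^2\chi_b\,\omega(z_\nu^0)$. By Riemann sums, $\sum\Theta_\nu\bar\partial\beta_\nu\to-\omega$ weakly in $L^4$, uniformly in the parameters. Compactness of $G$ proves the claim.

Step 1 now gives a continuous family of holomorphic maps $f_{s,t}$. The zeros are regular, so we can also solve the equation after perturbing it by a small form supported in a disc away from the bubbles. Differentiating shows that all such forms are zero in $H^1(f^*T_X(-P))$. By Serre duality and unique continuation, this group vanishes.

**Step 5: the homotopy class.** Scaling $\zeta$ and the $v_\nu$ to zero deforms $f_{s,t}$ to the topological gluing of $u_s$ with the $\phi_\nu$. That family is defined on all of $D^k\times[0,1]$. At $t=0$ it is $\sigma^Nu_s$, where $N$ is the number of bubbles.

For $s\in\partial D^k$ and $t=0$, the estimates persist as $\varepsilon\to0$ with $h$ fixed. The solutions then converge to the nodal curves that define $\sigma^N$. Thus $f_{s,t}$, on $D^k\times\{1\}\cup\partial D^k\times[0,1]$, is the required compression of $\sigma^Nu$. ∎

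From now on $X$ is Fano and satisfies (D) and (a). Let $\gamma_1,\gamma_2,\dots$ be the finitely many free classes spanning $\mathsf C$, and let $\Lambda$ be the monoid they generate. We use two standard facts:

- $\Lambda$ contains all deep elements of the group $\mathbb Z\Lambda$.
- For $N>0$, the classes of depth at least $N$ form a finite union of sets $\alpha_0+\Lambda$.

**Corollary 3.1.** *For deep $\alpha$ and very general $x$, the space $M_\alpha(x)$ is nonempty and connected.*

*Proof.* Theorem 3 gives $\Pi_x[\phi_0^{-1}]=H_2(X,\mathbb Z)$. So each coset of the finite index subgroup $\mathbb Z\Lambda$ contains a free class. Hence the image of some finitely generated Galois-stable submonoid $\Pi'\subset\Pi_x$ contains all deep classes.

The congruence on $\Pi'$ given by equality of classes is finitely generated (Rédei's theorem). So a single $N$ satisfies $\phi_0^Nc=\phi_0^Nc'$ whenever $c,c'\in\Pi'$ have the same class. Every $\phi_0^Nc$ is therefore Galois invariant. By (a), the Galois group is transitive on $\pi_0M_\alpha(x)$. ∎

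## 4. Degenerating the source to concurrent lines

Choose very ample divisors $H_1,\dots,H_\rho$ forming a basis of $H^2(X,\mathbb Q)$. Let $\hat X\subset\prod_lH^0(H_l)^\vee$ be the multicone over $X$. Let $\hat X^\circ$ be the locus where all $\rho$ components are nonzero. It is a bundle over $X$ with group $\mathbb T=(\mathbb C^*)^\rho$.

Fix distinct $p_1,\dots,p_m\in\mathbb C$ and points $x_1,\dots,x_m\in X$, each very general. Consider the flat family of affine curves
$$C_\tau=\{u\in\mathbb C^m:(p_j-p_i)u_iu_j=\tau(u_j-u_i)\text{ for all }i,j\}.$$
For $\tau\neq0$, the formulas $u_i=\tau/(t-p_i)$ identify $C_\tau$ with $\mathbb P^1\setminus\{p_1,\dots,p_m\}$. The curve $C_0$ is the union of the coordinate axes. Every point other than the $p_i$ tends to the origin as $\tau\to0$. We compactify by adding the points $p_i=\{u_i=\infty\}$.

Put $e_l=\lceil H_l\cdot\alpha/m\rceil$. Let $W$ be the scheme of pairs $(\tau,F)$, modulo $\mathbb T$, where $F:C_\tau\to\hat X$ has components
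$$F_l=c_l+\sum_{i=1}^m\sum_{j=1}^{e_l}c_{l,i,j}u_i^j$$
and $(c_{l,i,e_l})_l\in\hat X^\circ$ lies over $x_i$. A *base point* is a point where $F\notin\hat X^\circ$.

Let $f$ have class $\alpha$ and satisfy $f(p_i)=x_i$. Write it in terms of vector polynomials $f_l(t)$. For $\tau\ne0$, it defines a point $\iota(f,\tau)\in W$ by
$$F_l=\tau^{e_l}f_l(t)\Big/\prod_i(t-p_i)^{e_l}.$$
The only possible base point is $t=\infty$. There $F_l$ vanishes to the fixed order $me_l-H_l\cdot\alpha<m$.

The coefficient of $u_i^j$ is proportional to $\tau^{e_l-j}$. So **$\iota$ extends continuously to $\tau=0$**, and the only base point of $\iota(f,0)$ is the origin.

On each axis, a point of $W_0$ defines a map $g_i\in M_{\alpha_i}(x_i)$, which we call a *branch*. Put $\delta=\deg\alpha-\sum\deg\alpha_i$.

**Lemma 4.1.** *Consider the points of $W_0$ that are limits of points $\iota(f,\tau)$, with $f$ varying. Those with a given $\delta$ form a set of dimension at most $\deg\alpha-\delta/2+\rho m$. Their base points have total multiplicity $O(\delta+1)$, and $\alpha_i=\alpha/m+O(\delta+1)$. The constants depend only on $X$ and $m$.*

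*Proof.* Approach the point along a curve and take the stable limit. Besides the branches, it consists of a tree over the origin and a nonconstant tree at each other base point. These trees have total degree $\delta$.

Curves of degree one are not free, so they lie in a proper closed subset missing the $x_i$. Given the branches, a tree of degree one therefore has finitely many possible positions. At most $\delta/2$ base points remain free to move. The branches contribute $\deg\alpha-\delta$ parameters, and the leading coefficients at most $\rho m$. This gives the dimension bound.

The number of zeros of $F_l$ on the $i$-th axis is $e_l-H_l\cdot\alpha_i\ge0$. The sum of these numbers over $i$ is $O(\delta+1)$. ∎

## 5. Almost all curves split off a leaf

Fix a class $\gamma$ so deep that $M_\gamma(x)$ is connected and each $\gamma-\gamma_a$, including $\gamma-\gamma_0$, is a free class. A *leaf* is a free curve of class $\gamma$. By §2, gluing a leaf at a very general point factors through gluing $\phi_0$. It also factors through gluing a curve of any class $\gamma_a$.

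Let $S>0$ be a divisor on $\mathbb P^1$, and let $j:S\to X$ be a morphism. Let $N(j)$ be the smooth stack consisting of:

- maps $f$ with $f|_S=j$ and $H^1(f^*T_X(-S))=0$;
- stable maps obtained from such a map, the *handle*, by attaching one leaf away from $S$.

The second kind form a divisor. Call $(f,S)$ *good* if $f$ lies in a connected component of $N(f|_S)$ that meets this divisor. Goodness persists when $S$ decreases. Call $f$ *$r$-good* if $(f,S)$ is good for all $S$ of degree $r$.

As $S$ and $j$ vary, both $N(j)$ and its divisor form smooth families. So good pairs form a Zariski open set. Divisors of degree $r$ form a projective space, so $r$-good maps also form a Zariski open set.

**Lemma 5.1.** *Let $\mathcal C$ be a smooth surface over a disc, with general fibre $\mathbb P^1$ and special fibre a reduced tree. Let $f:\mathcal C\to X$ be holomorphic, and let $\mathcal S$ be an effective horizontal divisor of degree $r$. For a component $C$ of the tree, let $b_C\ge0$ be the least integer such that $f^*T_X|_C(b_C)$ is globally generated.*

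*Fix a component $C_1$, with $\nu$ nodes. There is a divisor $S_1$ on $C_1$ of degree $r+\nu+\sum_{C\ne C_1}b_C$, supported on the nodes and on $\mathcal S$, with the following property. If $(f|_{C_1},S_1)$ is good, then $(f_\tau,\mathcal S_\tau)$ is good for small $\tau\neq0$.*

*Proof.* For $C\neq C_1$ put $d_C=b_C+\mathcal S\cdot C$, increased by one if $C$ meets $C_1$. For a node $e$, let $Z_e$ be the subtree beyond $e$ as seen from $C_1$. Set
$$\mathcal D=\mathcal S+\sum_e\Big(\sum_{C\subset Z_e}d_C\Big)Z_e,\qquad S_1=\mathcal D|_{C_1}.$$
Then $S_1$ has the stated degree. Every $C\ne C_1$ lies in $\mathcal D$, and $f^*T_X(-\mathcal D)$ is globally generated on it.

Let $\mathcal X\to\mathcal C$ be the Néron blow-up of $\mathcal C\times X$ along the graph of $f|_{\mathcal D}$. Locally it is given by the substitution $z=z(f)+\eta z'$, where $\eta$ is an equation of $\mathcal D$. It is smooth over $\mathcal C$. Over $\mathcal D$ it is the vector bundle $f^*T_X(-\mathcal D)$.

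Sections of $\mathcal X$ over $C_1$ are maps $g$ agreeing with $f$ on $S_1$, and have normal bundle $g^*T_X(-S_1)$. Sections over a general fibre are maps agreeing with $f_\tau$ on $\mathcal S_\tau$.

Goodness gives a path of sections over $C_1$ that ends at a section with a leaf. By global generation, it extends to a path of sections over the whole tree, starting at $f$. Their normal bundles have $H^1=0$.

So the space of sections with at most one leaf is smooth over the disc along this path, and its leaf divisor is smooth over the disc at the endpoint. The path therefore deforms to nearby fibres. ∎

**Proposition 5.2.** *Fix $r$ and $c$. For deep $\alpha$ and very general $x$, the maps that are not $r$-good have codimension greater than $c$ in $M_\alpha(x)$.*

*Proof.* **Step 1: the general map is $r$-good.** Attach a leaf to a sufficiently free curve through $x$ and smooth. This gives $h$ with $h(0)=x$ such that $(h,(r+1)\cdot0)$ is good.

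Attach $r+1$ copies of $h$, at $0$, to a constant component at $x$. Attach also a free curve of class $\alpha-(r+1)[h]$. Smooth the result to a family in $M_\alpha(x)$.

Suppose no member of $M_\alpha(x)$ is $r$-good. After a base change we can choose $\mathcal S$ so that $(f_\tau,\mathcal S_\tau)$ is never good. But $\mathcal S$ misses one copy of $h$, which contradicts Lemma 5.1. As $M_\alpha(x)$ is irreducible, Step 1 follows.

**Step 2: a minimal counterexample.** Let $V\subset M_\alpha(x)$ be closed and irreducible. Let $\operatorname{rk}V$ be the number of positive summands of $f^*T_X$ for general $f\in V$. This is the rank at $f$ of $\mathrm{ev}_0:M_\alpha(x)\to X$. Put
$$\kappa(V)=\operatorname{codim}V+\dim\mathrm{ev}_0(V),\qquad\lambda(V)=\operatorname{codim}V+\operatorname{rk}V.$$
A general fibre of $\mathrm{ev}_0|_V$ has codimension $\kappa(V)$ in $M_\alpha(x)$. Hence
$$\operatorname{rk}V\le\kappa(V)\le\lambda(V).$$

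A *bad sequence* is a sequence of such $V$, with very general base points and depth tending to infinity, such that $\lambda(V)$ is constant and, for some fixed $r$, no member of any $V$ is $r$-good. If the proposition fails, a bad sequence exists. Choose one with the least possible value $\lambda_0$, over all $r$. We pass to subsequences freely, and $O(1)$ means bounded along the sequence.

We may assume that $V$ is invariant under $t\mapsto at+b$. Otherwise the closure of its orbit has smaller $\lambda$. The closure of $\mathrm{ev}_0(V)$ then contains $x$. So we can choose a general fibre $V_y$ with $y$ very general in $X$. It has pure dimension $\deg\alpha-\kappa(V)$ and is invariant under scaling.

**Step 3: breaking in half.** Apply §4 with $m=2$, after a change of coordinate, to the conditions $\infty\mapsto x$ and $0\mapsto y$. The closure of $\iota(V_y\times\mathbb C^*)$ meets $W_0$, and does so in dimension $\dim V_y$. By Lemma 4.1 it contains a point with $\delta=O(1)$. Both branches of that point have class $\alpha/2+O(1)$.

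For an exact dimension count we use a second closure. Let $Z_x$ be the affine space of $\rho$-tuples of vector polynomials of degrees $H_l\cdot\alpha$, with a fixed leading coefficient over $x$. Define $Z_y$ likewise. Take the closure of
$$\{(f(u),\,f(\epsilon/v),\,\epsilon):f\in V_y,\ \epsilon\neq0\}\subset Z_x\times Z_y\times\mathbb C.$$
Its fibre over $\epsilon=0$ has pure dimension $\dim V_y$. By scaling invariance, the degeneration just found gives a point of this fibre. Choose a component through that point.

The general point of this component defines maps $g_1\in M_{\alpha_1}(x)$ and $g_2\in M_{\alpha_2}(y)$. Their $H_l$-degrees are at least those at the special point, and sum to at most $H_l\cdot\alpha$. So again $\alpha_i=\alpha/2+O(1)$.

Suppose this general point has $b$ base points other than $u=0$ and $v=0$. Put
$$\delta'=\deg(\alpha-\alpha_1-\alpha_2)-b.$$
Each of the $b$ base points absorbs positive degree. So, in the stable limit, $g_1(0)$ and $g_2(0)$ are equal or are joined by a tree of degree at most $\delta'$. The pairs $(g_1,g_2)$ form an irreducible set $V'\subset M_{\alpha_1}(x)\times M_{\alpha_2}(y)$ of dimension at least $\dim V_y-b$. That is,
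$$\operatorname{codim}V'\le\kappa(V)-\delta'.$$

Let $V_1,V_2$ be the closures of its projections. By (D), fixing $g_1$ confines $g_2(0)$ to a set of dimension at most $\delta'$. Hence
$$\operatorname{codim}V'\geq\operatorname{codim}V_1+\kappa(V_2)-\delta'.$$
The same holds with the indices exchanged. Adding the two inequalities gives
$$2\lambda_0\ge2\kappa(V)\ge\sum_{i=1}^2\big(\operatorname{codim}V_i+\kappa(V_i)\big)\ge\lambda(V_1)+\lambda(V_2).\tag{1}$$

**Step 4: the contradiction.** In the stable limit, $g_1$ and $g_2$ are free and the other components have bounded total degree. Choose $\mathcal S$ as in Step 1 and apply Lemma 5.1. It shows that neither $g_i$ is $r'$-good, for some $r'=O(1)$.

So both $V_1$ and $V_2$ form bad sequences. By minimality, equality holds throughout (1). In particular,
$$\kappa(V)=\lambda(V),\qquad\kappa(V_1)=\operatorname{rk}V_1,\qquad\lambda(V_1)=\lambda_0.$$
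The sequence $V_1$ is also minimal, so the first equality applies to it. This gives $\operatorname{codim}V_1=0$, contradicting Step 1. ∎

## 6. Homology comes from smaller classes

Fix $P\ni\infty$ and $p_1,\dots,p_m\notin P$. Given $\mathbf y:P\to X$ and very general points $x_i$, let $(\mathbf y,\mathbf x)$ be the marking that also sends $p_i$ to $x_i$. Put $M=M_\alpha(\mathbf y,\mathbf x)$ and $D=\dim M$. Choose $\tau_0>0$ so that, for $|\tau|\le\tau_0$, the discs $\Delta_i=\{1\le|u_i|\le\infty\}$ are disjoint and miss $P$.

Choose a pointed leaf through $x_i$ that is immersive at its marked point, and so has no automorphisms. Choose a small semialgebraic neighbourhood $U_i\cong B_i\times(\text{ball})$ of it among pointed leaves, where $B_i$ is a ball about $x_i$. A leaf attached at $q\in\Delta_i\setminus\{p_i\}$ is *tethered* if:

- it lies in $U_i$;
- $\operatorname{Re}u_i(q)>1$;
- the handle maps the ray $u_i(q)+\mathbb R_{\ge0}$ into $B_i$.

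For $\tau\ne0$, enlarge $M$ to a manifold $\hat M_\tau$ by allowing at most one tethered leaf in each $\Delta_i$. If the leaves are indexed by $I$, the handle must lie in $M_{\alpha-|I|\gamma}(\mathbf y,\mathbf x)$. The added locus is a normal crossings divisor. Its real oriented blow-up $\tilde M_\tau$ is a manifold with corners, with interior $M$.

Let $\partial=\bigcup_i\partial_i$ be the boundary of $\tilde M_{\tau_0}$, and put $\partial_I=\bigcap_{i\in I}\partial_i$. For a given handle, the space of tethered leaves in $\Delta_i$ is contractible: move $q$ along the ray. Recording the handle and the gluing angles thus gives an equivalence
$$\partial_I\simeq M_{\alpha-|I|\gamma}(\mathbf y,\mathbf x)\times(S^1)^I.\tag{2}$$
Under (2), the map to $\tilde M_{\tau_0}\simeq M$ glues leaves at the points $p_i$, $i\in I$, with the given angles.

**Proposition 6.1.** *For deep $\alpha$, uniformly in $\mathbf y$ and $\mathbf x$, the map $H_j(\partial;\mathcal L)\to H_j(M;\mathcal L)$ is onto for all $j<m$ and all local systems $\mathcal L$.*

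*Proof.* Modify $W$ over $|\tau|<\tau_0$ by forbidding base points in the $\Delta_i$ and allowing at most one tethered leaf in each. Call the result $\hat W$. It is a Hausdorff complex space. It is open, in the classical topology, in the algebraic stack of such curves with line bundles and sections. Contracting leaves to base points maps it to $W$ with fibres of bounded dimension.

The $\hat M_\tau$ form a locally closed submanifold $\hat{\mathcal M}\subset\hat W$. Consider the inclusions
$$M\times\{0<|\tau|<\tau_0\}\xrightarrow{\ a\ }\hat{\mathcal M}\xrightarrow{\ b\ }\hat W\setminus\hat W_0 .$$
Put $\mathcal G=b_!Ra_*\mathcal L$, and let $\Psi$ be its complex of nearby cycles on $\hat W_0$. We have $\dim\operatorname{supp}\mathcal H^q\mathcal G\le D+1-q$. The vanishing theorem for nearby cycles [Sch, Chapter 6], which holds for arbitrary coefficients, gives
$$\dim\operatorname{supp}\mathcal H^q\Psi\le D-q.\tag{3}$$
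We shall prove that
$$H^i_c(\hat W_0,\Psi)=0\quad\text{for }i>2D-m.\tag{4}$$
It suffices to do so on the pieces of a finite filtration by closed sets. By (3), it holds on any piece of dimension at most $D-m$.

**Step 1: discarding bad points.** We have $D=\deg\alpha-O(1)$. By Lemma 4.1, outside a subset of $\operatorname{supp}\Psi$ of dimension at most $D-m$, the total base multiplicity is at most a constant $C$, and the handles have classes $\alpha/m+O(1)$.

On the $i$-th axis, let $S_i$ be the divisor with multiplicity $1$ at $\infty$ and multiplicity $R$ at the origin and at each base point. Here $R$ is large in terms of $C$, $P$, $m$ and $X$.

Call a point of $\hat W_0$ *good* if its total base multiplicity is at most $C$ and every $(g_i,S_i)$ is good, where $g_i$ includes its leaf if it has one. The degrees of the $S_i$ are bounded. So, by Proposition 5.2, for deep $\alpha$ the points of $\operatorname{supp}\Psi$ that are not good form a set of dimension at most $D-m$.

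Stratify by the multiplicities of the base points, and let $\Sigma$ be the good part of a stratum. Let $\pi$ be the map on $\Sigma$ that records:

- the base divisors;
- the jets $g_i|_{S_i}$;
- the lowest nonzero Taylor coefficients of the $F_l$ at the origin along each axis, modulo $\mathbb T$.

With these data fixed, the branches vary independently. So each connected component of a fibre of $\pi$ is a product $\hat\Phi=\prod_i\hat\Phi_i$. Here $\hat\Phi_i$ is a component of $N(g_i|_{S_i})$, with its untethered leaves removed.

Each $\hat\Phi_i$ is connected and contains a curve with a tethered leaf. Indeed, goodness provides some leaf. The handle passes through the very general point $x_i$. So the space of leaves attached to it is smooth over $\mathbb P^1\setminus S_i$ with connected general fibre. This space is therefore connected, and we can slide the leaf to a tethered position.

**Step 2: a local product structure.** We claim that near a good point $w\in\hat\Phi$ there is an isomorphism $\hat W\cong Y\times\hat\Phi$ with two properties. The function $\tau$ and the subset $\hat{\mathcal M}$ are pulled back from $Y$. The leaf loci are pulled back from $\hat\Phi$. This is analogous to the Drinfeld–Grinberg–Kazhdan theorem on arc spaces.

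Let $E_1,\dots,E_\rho$ be the Euler fields on $\hat X$. Fix, depending only on $X$, a finite-dimensional space of vector fields on $\hat X$ of one multidegree that vanish on $\hat X\setminus\hat X^\circ$ and span $T\hat X^\circ$. Choose $v_1,\dots,v_n$ in it that complete the $E_l$ to a frame over the finitely many values of the $g_i$ at the origin and base points. Put
$$\ell=\sum_iu_i,\qquad\theta=\prod_{z\in P}(\ell-\ell(z))^m.$$

On the universal curve near $w$, define a vector bundle $\mathcal E$ as follows. Near the origin and base points of $w$, it is free on the $E_l$ and the $\theta v_j$. Elsewhere it is the pullback of $T\hat X^\circ/\mathbb T$, with the image in $T_X$ required to vanish at the $p_i$. Sections of $\mathcal E$ give first-order deformations of $F$.

Along each axis, the images of the $\theta v_j$ in $g_i^*T_X$ are a local frame times a function with a zero of bounded order. So for $R$ large, $\mathcal E_w/\mathcal O^\rho$ contains $\bigoplus_ig_i^*T_X(-S_i)$ with finite colength. The curve has arithmetic genus zero. Hence $H^1(\mathcal E_w)=0$, and the same holds nearby.

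A vector field on $\hat\Phi$ deforms the curve, through the attaching points and smoothing parameters of the leaves, and it deforms $F$. Near the origin and base points, the deformation of $F$ is a section of $\mathcal E$. Indeed, by the choice of $R$ and the definition of $\pi$, its coefficients in the frame are regular on each axis and vanish at the origin.

Extend the deformation of the curve to a neighbourhood of $w$, keeping $\tau$ fixed. The compatible deformations of $F$ of this form are the sections of an $\mathcal E$-torsor. By $H^1=0$ and base change, the given section over $\hat\Phi$ extends.

Thus vector fields on $\hat\Phi$ extend locally to $\hat W$, and tangency to each leaf locus can be preserved. Extend the coordinate fields of a chart adapted to the leaf loci. Their flows, applied to a transversal slice $Y$, give the product.

These flows fix $\tau$. They preserve the locus $F\in\hat X^\circ$. Near $P$ they change $F$ modulo $\theta$ only by units. So they preserve the prescribed vanishing at $t=\infty$ and the marking $\mathbf y$.

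Unobstructedness is automatic near $w$, because $\mathcal E$ maps generically onto $f^*T_X(-P-\sum p_i)$. So the flows preserve $\hat{\mathcal M}$, which proves the claim.

**Step 3: the Künneth argument.** Let $a':\Phi\to\hat\Phi$ be the inclusion of the locus without leaves. Put $e=\dim\Phi$, which is constant on $\Sigma$. By Step 2, $\Psi|_\Phi$ has locally constant cohomology sheaves, and $\Psi|_{\hat\Phi}=Ra'_*(\Psi|_\Phi)$.

The real blow-up $\tilde\Phi$ is a product of $m$ connected manifolds with nonempty boundary. So $(\tilde\Phi,\partial\tilde\Phi)$ has the homotopy type of a relative CW complex with no cells of dimension below $m$. For any local system $\mathcal H$, duality gives
$$H_c^{2e-j}(\hat\Phi,Ra'_*\mathcal H)=H_j(\tilde\Phi,\partial\tilde\Phi;\mathcal H)=0\qquad(j<m).$$
Hence $\mathcal H^q\Psi|_\Phi$ contributes to $R\pi_!\Psi$ only in degrees at most $q+2e-m$. By (3), it does so only over a set of dimension at most $D-q-e$. In the Leray spectral sequence its total degree is therefore at most
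$$2(D-q-e)+q+2e-m\le2D-m.$$
This proves (4).

**Step 4: specialization.** Restrict to real $\tau\geq0$, and let $h$ be the inclusion of the part with $\tau>0$. The stalk of $R\tau_!Rh_*\mathcal G$ at $0$ is $H_c^*(\hat W_0,\Psi)$. Its stalk at $\tau>0$ is $H_{2D-*}(\tilde M_\tau,\partial\tilde M_\tau;\mathcal L)$.

A class $\xi\in H_j(M;\mathcal L)$ is dual to a cohomology class supported on a compact set $K$. Since $\iota$ extends to $\tau=0$, the set $\iota(K\times[0,\tau_0))\subset\hat W$ is proper over $[0,\tau_0)$. So $\xi$ defines a section of $R^{2D-j}\tau_!Rh_*\mathcal G$.

For $j<m$, this section vanishes at $0$ by (4), and hence for small $\tau$. So $\xi$ comes from $\partial\tilde M_\tau\subset\partial$. ∎

## 7. Proof of Theorem 1

If (b) holds, then $M_\alpha(x)$ is connected for deep $\alpha$, which gives (a). We prove the converse.

Consider markings with $\mathbf y(\infty)=x$. Write $\tilde H_*$ for homology with coefficients in $\mathbb Z[\pi_1\Omega_\alpha(\mathbf y)]$. This ring is Noetherian, since the group is finitely generated abelian. The groups $\tilde H_j$ of both $M_\alpha(\mathbf y)$ and $\Omega_\alpha(\mathbf y)$ are finitely generated over it. We prove the following by induction on $k$.

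> $(I_k)$ For each $P$, for deep $\alpha$ and all $\mathbf y$, the map $\tilde H_jM_\alpha(\mathbf y)\to\tilde H_j\Omega_\alpha(\mathbf y)$ is bijective for $j\le k$.

Uniformity in $\mathbf y$ comes from two facts. First, for fixed $\alpha$ and $P$, the homotopy type of the inclusion is constant on the strata of an algebraic stratification of the space of markings [Ve]. Second, an increasing sequence of constructible sets covering a complex variety stabilizes.

**Surjectivity.** Fix $j$ and $\alpha_0$. By Theorem 3, the map on $\tilde H_j$ is onto in class $\alpha_0+N\gamma_0$ for large $N$. By the two facts, one $N$ serves for all $\mathbf y$. Surjectivity persists under gluing, and finitely many sets $\alpha_0+N\gamma_0+\Lambda$ contain all deep classes. So surjectivity holds in each degree for deep $\alpha$.

**A recursion for the kernel.** Assume $(I_{k-1})$, which is empty for $k=0$. For deep $\alpha$, the relative homology of $(\Omega_\alpha,M_\alpha)$ then vanishes in degrees at most $k$, with all local coefficients. Moreover,
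$$\tilde H_{k+1}(\Omega_\alpha,M_\alpha)=K_\alpha:=\ker(\tilde H_kM_\alpha\to\tilde H_k\Omega_\alpha).$$

Take $m\geq k+2$ and a marking $(\mathbf y,\mathbf x)$ as in §6. The maps $\partial_I\to\Omega_\alpha\times(S^1)^I$ induce, on homotopy colimits over nonempty $I$, a map
$$\partial\to\Omega_\alpha\times S^{2m-1}.$$
Here we used that the join of $m$ circles is $S^{2m-1}$.

By (2), the $I$-th map is equivalent to the inclusion in class $\alpha-|I|\gamma$ times $(S^1)^I$. Its relative homology therefore vanishes in degrees at most $k$. By the Mayer–Vietoris spectral sequence, $\tilde H_{k+1}(\Omega_\alpha\times S^{2m-1},\partial)$ is generated by $m$ copies of $K_{\alpha-\gamma}$.

Proposition 6.1 lifts every element of $K_\alpha$ to $\partial$. Hence there is an $N_0$, independent of $\mathbf y$ and $\mathbf x$, such that in depth at least $N_0$,
$$K_\alpha(\mathbf y,\mathbf x)=\sum_{i=1}^m\sigma_iK_{\alpha-\gamma}(\mathbf y,\mathbf x).\tag{5}$$
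Here $\sigma_i$ glues a leaf at $p_i$.

**Vanishing of the kernel.** Let $\alpha_0$ have depth at least $N_0$. Each $\sigma_i$ factors through gluing $\phi_0$. So by Theorem 3, a power of $\sigma_i$ kills the finitely generated module $K_{\alpha_0}$. The $\sigma_i$ commute up to deck transformations. Iterating (5) therefore gives $K_{\alpha_0+N\gamma}=0$ for large $N$.

Each $\sigma_i$ also factors through gluing a curve of class $\gamma_a$. So in depth at least $N_0$, (5) shows that $K_\alpha=0$ implies $K_{\alpha+\gamma_a}=0$ for each generator $\gamma_a$ of $\Lambda$. It also implies $K_{\alpha+\gamma}=0$.

Consider the set of $\mathbf y$ for which $K_{\alpha_0+N\gamma}(\mathbf y,\mathbf x)=0$ for general $\mathbf x$. These sets are constructible, increase with $N$, and cover all markings. So one $N$ serves for all $\mathbf y$.

Finitely many sets $\alpha_0+N\gamma+\Lambda$ contain all deep classes. Therefore $K_\alpha(\mathbf y,\mathbf x)=0$ for deep $\alpha$, all $\mathbf y$, and general $\mathbf x$.

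**Removing the extra points.** Let $M'\subset M_\alpha(\mathbf y)$ be the union of the $M_\alpha(\mathbf y,\mathbf x)$ over all $\mathbf x\in X^m$. By Proposition 5.2, its complement has arbitrarily large codimension for deep $\alpha$. So we may replace $M_\alpha(\mathbf y)$ by $M'$.

Evaluation $M'\to X^m$ is a submersion, and $\Omega_\alpha(\mathbf y)\to X^m$ is a fibration. Stratify $X^m$ so that the former is a fibre bundle over each stratum. On every fibre, the relative homology vanishes in degrees at most $k$. On the general fibre it also vanishes in degree $k+1$.

By the Thom isomorphism, a stratum of complex codimension $c>0$ contributes only in degrees at least $k+1+2c$. Hence $\tilde H_{k+1}(\Omega_\alpha(\mathbf y),M')=0$. This proves $(I_k)$.

**The fundamental group.** By $(I_0)$ and $(I_1)$, for deep $\alpha$ the map $\pi_1M_\alpha(\mathbf y)\to\pi_1\Omega_\alpha(\mathbf y)$ is onto, with perfect kernel. It remains to show that $\pi_1M_\alpha(x)$ is abelian.

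Take $m=3$ and $M=M_\alpha(x,\mathbf x)$. All $\partial_I$ are connected. Let $H\subset\Gamma=\pi_1M$ be the image of $\pi_1\partial$. By Proposition 6.1, $H_1(H;\mathcal L)\to H_1(\Gamma;\mathcal L)$ is onto for every $\Gamma$-module $\mathcal L$.

Equivalently, $\mathbb Z[\Gamma/H]\to\mathbb Z$ is a pure epimorphism. It splits, because $\mathbb Z$ is a finitely presented $\mathbb Z[\Gamma]$-module. So $\mathbb Z[\Gamma/H]$ has an invariant element of augmentation one, which forces $H=\Gamma$.

Let $K'_\alpha$ be the kernel of $\pi_1M_\alpha(x,\mathbf x)\to\pi_1\Omega_\alpha(x,\mathbf x)$. It is normally finitely generated. Each map $\partial_I\to\Omega_\alpha\times(S^1)^I$ is onto on $\pi_1$. So van Kampen's theorem and $H=\Gamma$ show that $K'_\alpha$ is normally generated by the $\sigma_iK'_{\alpha-\gamma}$.

This is the analogue of (5). The same argument gives $K'_\alpha=1$ for deep $\alpha$ and general $\mathbf x$. Thus the general fibre of $M'\to X^m$ has abelian fundamental group.

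The map $M'\to X^m$ is smooth and surjective, with connected fibres and simply connected base. So the fundamental group of its general fibre maps onto $\pi_1M'=\pi_1M_\alpha(x)$ [No, Lemma 1.5]. This group is therefore abelian.

Hence $i_\alpha$ is an isomorphism on $\pi_1$. Now $(I_k)$ and the relative Hurewicz theorem for universal covers give (b). ∎

## 8. Proof of Corollary 2

**Del Pezzo surfaces.** There are finitely many rational curves of degree one, so (D) holds. The nef cone is spanned by classes of conic fibrations and pullbacks of lines in $\mathbb P^2$, and these are free. So every rational polyhedral subcone is spanned by free classes.

For a nef class of degree at least three, the free maps that are birational onto their images form an irreducible family, if there are any. This is due to Testa [Te]; see [BLRT] for arbitrary surfaces of degree one.

Any other component consists generically of $e$-fold covers, with $e\ge2$, of free curves of some class $\beta$. Comparing dimensions gives
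$$(2e-2)+(\deg\beta-1)=e\deg\beta-1,$$
so $\deg\beta=2$.

Suppose that $\beta$ is ample. Then $\beta^2$ is positive and even, and $\beta^2K_X^2\le4$ by the Hodge index theorem. So $K_X^2\le2$. Moreover, either $\beta$ is proportional to $K_X$, or $K_X^2=1$ and $\beta^2=2$. In the latter case $\beta+K_X$ is the class of a $(-1)$-curve orthogonal to $\beta$, which contradicts ampleness.

Thus (a) holds on the whole nef cone when $K_X^2\geq3$, and Theorem 1 gives (1).

For (2), choose rational linear forms $\ell_j$ cutting out $\mathbb RK_X$. Apply Theorem 1 to the finitely many cones $\mathrm{Nef}(X)\cap\{\pm\ell_j\geq0\}$.

**General hypersurfaces.** Let $X\subset\mathbb P^N$ be general of degree at most $N-2$. Riedl and Yang [RY] prove that $\overline{\mathcal M}_{0,0}(X,\alpha)$ is irreducible. They also prove that $\overline{\mathcal M}_{0,1}(X,\alpha)\to X$ is flat of relative dimension $\deg\alpha-2$. These statements give (a) and (D), and hence (3).

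**Cubics.** For a smooth cubic of dimension $n\ge4$, Coskun and Starr [CS] prove that $\overline{\mathcal M}_{0,0}(X,\alpha)$ is irreducible. The only curves of anticanonical degree below $n$ are lines, which have degree $n-1$. The lines through a point lie in its tangent hyperplane section. So (a) and (D) hold, which gives (4). ∎
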